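\documentclass[11pt]{article}
\usepackage[margin=.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mi}{\mathrm i}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathsf A}
\newcommand{\ball}{\mathbb B}
\newcommand{\Bas}{\mathcal B}
\newcommand{\bfm}{\mathbf M}
\newcommand{\lo}{\mathrm{long}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{dfn}{Definition}
\newtheorem{lmm}{Lemma}
\newtheorem{hyp}{Hypothesis}

\title{A solver of almost surface cost for the 3D convected Helmholtz equation around obstacles with edges and corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Trefftz and quasi-Trefftz methods exploit the fact that time-harmonic waves in three dimensions are determined by two-dimensional data. At wavenumber $\kappa$ this suggests a cost of order $\kappa^2$, against $\kappa^3$ for a discretization of the volume. We prove that this gain can be realized in inhomogeneous media for the entire computation, including the set-up and the solution of the linear system. The setting is scattering in an arbitrary smooth subsonic flow, uniform at infinity, by a sound-hard or sound-soft obstacle which may be non-convex and may have edges and corners. For all $\varepsilon>0$ and $N$ we construct an algorithm that reaches the accuracy $\kappa^{-N}$ in $O(\Theta\kappa^{2+\varepsilon})$ operations. Here $\Theta$ is the normalized norm of the cut-off resolvent, assumed to grow at most polynomially. No Green's function is supposed to be known, and caustics and trapped rays are allowed.
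\end{abstract}

\section{Introduction}
Sound of a single frequency travelling through a steady flow, of density $\rho>0$ and Mach vector $\bfm$ with $|\bfm|<1$, obeys the convected Helmholtz equation
\begin{equation}\label{eq:CH}
-\nabla\cdot\big(\rho(\nabla u-(\bfm\cdot\nabla u)\bfm+\mi\kappa u\bfm)\big)-\rho(\kappa^2u+\mi\kappa\bfm\cdot\nabla u)=0 .
\end{equation}
This is the case $\A=\rho(I-\bfm\bfm^T)$, $b=\rho\bfm$, $\mu=\rho$, $z=\kappa$ of
\begin{equation}\label{eq:L}
\mathcal L_zu:=-\nabla\cdot(\A\nabla u+\mi zbu)-\mi z\,b\cdot\nabla u-z^2\mu u=0,
\end{equation}
which also covers inhomogeneous anisotropic media at rest. Our subject is the cost of solving three-dimensional scattering problems for \eqref{eq:L} when $\kappa$ is large.

Trefftz methods reduce the number of unknowns by using local solutions of the equation as basis functions \cite{survey}. Generalized Plane Waves (GPWs) carry this idea over to variable coefficients \cite{IGD}, and Imbert-G\'erard and Sylvand \cite{IGS} built three families of such quasi-Trefftz functions for \eqref{eq:CH}. They proved that $(n+1)^2$ of these functions approximate solutions to the same order as the roughly $n^3/6$ polynomials of degree $n$. Their theorem is local and holds at fixed wavenumber. They leave open the effect on computing time, in particular at high frequency. The best one can hope for is that the same passage from a cube to a square holds for the total work, as a function of $\kappa$.

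Earlier results stop short of this. Piecewise polynomials need a number of unknowns of order $\kappa^3$ \cite{Gal}, and fast volume solvers such as \cite{EY} aim at a cost proportional to that number. In smooth media without obstacles, phase space localization lowers the number of unknowns to about $\kappa^{5/2}$ \cite{CDI,CIP}. Hadamard's expansion has been combined with butterfly algorithms to apply the Green's function of a smooth medium on volume grids, in the absence of caustics in \cite{LSBQ} and by means of secondary sources in \cite{LQB}.

For constant coefficients, boundary integral equations have about $\kappa^2$ unknowns, and their matrices can be applied in almost linear time \cite{MB,CDY}. The difficulty is to invert them. Even for analytic obstacles of positive curvature, the bound on the number of GMRES iterations for the standard formulation is $O(\kappa^{1/3})$, and experiments indicate that it is nearly attained \cite{GMS}. The observed cost of the butterfly direct solver \cite{GLHM} corresponds to $\kappa^3\log\kappa$. We are not aware of a published bound below $\kappa^3$ on the total work for obstacle scattering in general smooth media, nor for general polyhedra in a homogeneous medium.

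\subsection{Central results}
We consider smooth coefficients and a Lipschitz obstacle bounded by finitely many smooth patches. The input is any boundary datum oscillating at the scale $1/\kappa$. The output is the scattered field on a prescribed surface, with an error of at most $\kappa^{-N}$. For all $\varepsilon>0$ and $N$ we prove two bounds on the number of operations, both including the set-up.
\begin{enumerate}
\item At the damped wavenumber $\kappa+\mi\sigma$, with $\kappa^{-C_0}\le\sigma\le1$, the number of operations is $O(\kappa^{2+\varepsilon}/\sigma)$. No assumption is made on the rays; see Theorem~\ref{thm:damped}.
\item At the real wavenumber $\kappa$, if the cut-off resolvent has $L^2$ norm at most $\Theta/\kappa$ with $1\le\Theta\le\kappa^{C_0}$, the number of operations is
\[
O(\Theta\,\kappa^{2+\varepsilon});
\]
see Theorem~\ref{thm:real}. Corollary~\ref{cor} lists cases in which $\Theta$ is bounded.
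\end{enumerate}
A general datum already consists of about $\kappa^2$ independent numbers. So, for bounded $\Theta$, the cost is almost linear in the size of the input.

The proof rests on a balance between two effects. A problem with damping $\sigma$ can be reduced to about $M$ problems with damping $M\sigma$. On the other hand, a wave with damping $\sigma\ge1$ only travels a distance of about $1/\sigma$, and it can meet the boundary twice within that distance only by grazing it or by passing close to an edge. We show that these interactions can be computed in about $\kappa^2/\sigma$ operations. Every level of the resulting hierarchy then has the same total cost. A second use of this hierarchy, on auxiliary surfaces placed in the fluid, replaces the unknown Green's function.

Several tools are borrowed. The recurrence that links two levels is that of convolution quadrature \cite{Lub}, and its stability comes from coercivity at complex frequencies \cite{BHD}. The sparsity of oscillatory boundary operators in local cosine bases was observed in \cite{BCG}, and it was proved for wave atoms on smooth plane curves in \cite{DY}. The special role of grazing waves is also exploited by the direct solvers discussed in \cite{GHMA}. Our auxiliary surfaces play the role of the secondary sources of \cite{LQB}.

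\subsection{Preliminaries}\label{ssec:prelim}
We write $\ball_R$ for the ball of radius $R$ centered at the origin.

\begin{hyp}\label{hyp:med}
The real symmetric positive definite matrix $\A$, the real vector $b$ and the positive function $\mu$ are $\mathcal C^\infty$ on $\R^3$ and constant outside $\ball_R$.
\end{hyp}

\begin{hyp}\label{hyp:obs}
The obstacle $\mathcal O$ is a Lipschitz open set with $\overline{\mathcal O}\subset\ball_R$. Its boundary $\Gamma$ is a finite union of \emph{patches}, that is, images of $[0,1]^2$ under $\mathcal C^\infty$ embeddings. Two distinct patches are disjoint, or meet in one vertex, or meet in one full edge on which their parametrizations agree up to orientation.
\end{hyp}

This includes smooth obstacles and all Lipschitz polyhedra. Let $\Omega=\R^3\setminus\overline{\mathcal O}$, and let $\nu$ be the unit normal pointing out of $\Omega$. For $x\in\Gamma$, let $d(x)$ be the distance from its patch coordinates to the boundary of the square. Throughout, $r=|x-y|$. On a Lipschitz surface the geodesic and Euclidean distances are locally comparable. Hence $r$ is at least a constant times $d(x)+d(y)$ when $x$ and $y$ lie on distinct patches.

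The sesquilinear form associated with \eqref{eq:L} on an open set $U$ is
\[
a_z^U(u,v)=\int_U\A\nabla u\cdot\nabla\bar v+\mi z(u\,b\cdot\nabla\bar v-\bar v\,b\cdot\nabla u)-z^2\mu u\bar v .
\]
It is coercive for $\im z>0$, since
\begin{equation}\label{eq:coer}
-\im\big(\bar z\,a_z^U(u,u)\big)=\im z\int_U\A\nabla u\cdot\nabla\bar u+|z|^2\mu|u|^2 .
\end{equation}
For such $z$, the field $u(z)\in H^1(\Omega)$ is defined by one of the following problems.
\begin{itemize}
\item \emph{Hard case:} $a^\Omega_z(u,v)=\int_\Gamma g\bar v$ for all $v\in H^1(\Omega)$. For \eqref{eq:CH} with $\bfm\cdot\nu=0$, the boundary condition is $\rho\,\partial_\nu u=g$.
\item \emph{Soft case:} $\mathcal L_zu=0$ in $\Omega$ and $u=g$ on $\Gamma$.
\end{itemize}
The datum is continuous in the soft case, and in both cases it satisfies on each patch
\begin{equation}\label{eq:data}
|\partial^\alpha g|\le C_\alpha\kappa^{|\alpha|}\quad\text{for all }\alpha .
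\end{equation}
The field is sought on a surface $\Gamma'$. This is any fixed patch contained in $\Omega\cap\ball_R$ or, in the hard case, $\Gamma$ itself.

We count operations in exact arithmetic. Elementary functions, memory accesses, and point values of $g$, of the coefficients and of the parametrizations have unit cost. The algorithm may contain finitely many constants and cutoff functions that depend on the medium and the obstacle but not on $\kappa$. We will meet further smooth functions independent of $\kappa$, such as travel times. They are obtained from the coefficients by finitely many integrations of differential equations, applications of the implicit function theorem, differentiations and quadratures. For all $\delta>0$ and $N$, methods of sufficiently high fixed order evaluate them to accuracy $\kappa^{-N}$ in $O(\kappa^\delta)$ operations.

We fix $\delta\in(0,1/10)$ and take $\kappa$ large. The following conventions apply.
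\begin{itemize}
\item The letter $c$ in an exponent $c\delta$ is an \emph{absolute} constant, which may increase from line to line.
\item Constants hidden in $\lesssim$, $\simeq$ and $O(\cdot)$ are independent of $\kappa$ and $z$. They may depend on $\delta$, on the accuracy exponent $N$ and on orders of derivatives.
\item A quantity is \emph{polynomially bounded} if it is $O(\kappa^C)$ with $C$ independent of $N$. It is \emph{negligible} if it is $O(\kappa^{-N})$ for every $N$.
\item A frequency $z$ is \emph{admissible} if $\re z\ge0$, $|z|\simeq\kappa$ and $\im z\gtrsim\kappa^{-C}$.
\end{itemize}
Three lengths will be used, where $h_0$ and $h$ are powers of $2$:
\[
\boxed{\ \ell=\kappa^{-1-\delta},\qquad h_0\simeq\kappa^{-1},\qquad h\simeq\kappa^{-1/2-\delta}.\ }
\]
Finally we record a quadrature rule. Suppose that a function on a unit cube of fixed dimension has derivatives of order $j$ bounded by $O(\kappa^{N'+c\delta j})$. Then composite Gauss rules of high fixed order, with step $\kappa^{-(c+1)\delta}$, integrate it to any accuracy $\kappa^{-N}$.

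\section{A boundary integral formulation}

\subsection{Short and long travel times}
Let $G(x,y;z)$ be the kernel of $\mathcal L_z^{-1}$ on $\R^3$. For constant coefficients, with $|v|_*=(v\cdot\A^{-1}v)^{1/2}$, it is
\begin{equation}\label{eq:free}
G_0=\frac{e^{\mi z\tau_0(x-y)}}{4\pi\sqrt{\det\A}\,|x-y|_*},\qquad
\tau_0(v)=(\mu+b\cdot\A^{-1}b)^{1/2}|v|_*-b\cdot\A^{-1}v .
\end{equation}
In general we use the wave equation
\[
\mu\partial_t^2u+b\cdot\nabla\partial_tu+\nabla\cdot(b\,\partial_tu)-\nabla\cdot\A\nabla u=0 .
\]
It conserves the energy $\int\A\nabla u\cdot\nabla\bar u+\mu|\partial_tu|^2$, so it defines a unitary group $U(t)$ acting on pairs $(u,\partial_tu)$ in the energy space. Put $U[f]=\int_0^\infty f(t)e^{\mi zt}U(t)\,dt$, so that $U[f]U[f']=U[f*f']$. Then $\mathcal L_z^{-1}=\pi U[1]\iota$, where $\iota f=(0,f/\mu)$ and $\pi$ selects the first component.

Let $\tau(x,y)$ be the travel time along the short ray from $y$ to $x$. Choose $t_0>0$ so small that waves travel a distance less than $1/2$ in time $4t_0$, and that the local statements below hold for times up to $20t_0$. Take $0\le\psi\in\mathcal C_c^\infty(t_0,2t_0)$ with integral $1$, and set
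\[
T=U[\psi],\qquad Z=U[(1-1*\psi)*\psi],\qquad \chi=1-1*\psi*\psi .
\]
The time window of $Z$ belongs to $\mathcal C_c^\infty(t_0,4t_0)$, while $\chi=1$ near $0$ and $\chi=0$ beyond $4t_0$. In the energy norm $\|T\|\le e^{-t_0\im z}$, so $\|(I-T)^{-1}\|\lesssim1+1/\im z$. Since $U[1]=U[\chi]+U[1]T^2$ and $Z=U[1](I-T)T$, we have
\begin{equation}\label{eq:split}
G=\pi U[\chi]\iota+G^{\lo},\qquad G^{\lo}=\pi Z(I-T)^{-1}T\iota .
\end{equation}

A function of $(x,y)$ is called \emph{polar-smooth} if it is smooth in $(y,r,(x-y)/r)$ up to $r=0$.

\begin{lmm}\label{lmm:had}
Given an admissible $z$, the following statements hold.
\begin{enumerate}
\item[(i)] The function $\tau/r$ is positive and polar-smooth. For each $m$, the kernel of $\pi U[\chi]\iota$ equals
\[
G^m=e^{\mi z\tau}\Big(\frac{a_0}r+\sum_{j=1}^mz^{-j}a_j\Big)
\]
up to a remainder which is $O(\kappa^{-m})$ together with its first derivatives. The $a_j$ are polar-smooth and supported in $\{\tau\le4t_0\}$. At $r=0$, the functions $\tau/r$ and $a_0$ take the values given by \eqref{eq:free} for the coefficients frozen at $y$.
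\item[(ii)] The kernels of $T$ and $Z$ are smooth. In every $\mathcal C^i$ norm they have asymptotic expansions $e^{\mi z\tau}\sum_{j\ge-2}z^{-j}a_j'$, with smooth matrices $a'_j$ supported in $\{t_0\le\tau\le4t_0\}$.
\item[(iii)] For nearby points with $x'\ne x,y$, the function $x'\mapsto\tau(x,x')+\tau(x',y)$ is critical exactly on the ray from $y$ to $x$. There its value is $\tau(x,y)$, and its Hessian is positive definite on the plane orthogonal to the ray.
\end{enumerate}
\end{lmm}
\begin{proof}
The principal part of the wave operator defines a Lorentzian metric. Let $\gamma(t,x,y)$ be the squared geodesic interval from $(0,y)$ to $(t,x)$, positive inside the light cone. Hadamard's theorem, see \cite[Chapter 4]{Fri} or \cite[Section 2.5]{BGP}, states that near the diagonal the retarded fundamental solution equals
\[
W_{-1}\,\boldsymbol\delta(\gamma)+\sum_{j=0}^JW_j\gamma^j\,\mathbf 1_{\gamma>0}\qquad(t>0)
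\]
up to a function which vanishes for $t<0$ and has any prescribed number of continuous derivatives if $J$ is large. Here $\boldsymbol\delta$ is the Dirac mass, and the smooth functions $W_j$ solve transport equations along geodesics.

The function $\gamma(rt',y+re,y)/r^2$ is smooth in $(t',y,r,e)$. At $r=0$ it is the quadratic form of the frozen medium, which has one simple positive root in $t'$. By the implicit function theorem, $\tau/r$ and $\partial_t\gamma|_{t=\tau}/r$ are positive and polar-smooth.

Now integrate the fundamental solution against $\chi(t)e^{\mi zt}$. The Dirac term gives $e^{\mi z\tau}a_0/r$. Repeated integration by parts in $\int_\tau^\infty e^{\mi zt}\chi W_j\gamma^j\,dt$ gives the other terms as boundary values at $t=\tau$. It also bounds the remainders, since $\tau$ is Lipschitz. This proves (i). The entries of the kernel of $U(t)$ are obtained from the fundamental solution by differential operators of order at most $2$ in $(t,y)$, so the same computation proves (ii).

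For (iii), $\nabla_{x'}\tau(x',y)$ is the slowness vector of the ray arriving from $y$, and $-\nabla_{x'}\tau(x,x')$ is that of the ray leaving for $x$. They agree exactly when the second ray continues the first. The Hessian of each term has the form $r^{-1}(\nabla^2\tau_0(e)+O(r))$, where $r$ and $e$ are the length and direction of the corresponding chord. The matrix $\nabla^2\tau_0(e)$ is positive semi-definite with kernel $\R e$, and $e$ is within $O(r)$ of the tangent to the ray.
\end{proof}

\subsection{Forming the integral equation}
Define a potential $S$ and a boundary operator $K$ by their kernels:
\[
\begin{array}{lll}
\text{hard case:}&S=G,&K=2\,\nu(x)\cdot\big(\A(x)\nabla_x+\mi zb(x)\big)G,\\[2pt]
\text{soft case:}&S=-\nu(y)\cdot\big(\A(y)\nabla_y-\mi zb(y)\big)G,\quad&K=2S .
\end{array}
\]
Superscripts $m$ and ``long'' mean that $G$ is replaced by $G^m$ and $G^{\lo}$. By Lemma~\ref{lmm:had},
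\begin{equation}\label{eq:K}
K^m=e^{\mi z\tau}\Big(\frac{k_*}{r^2}+\frac{z\,k_{-1}}r+\frac1r\sum_{j=0}^mz^{-j}k_j\Big),
\end{equation}
where the coefficients are scalar products of $\nu$ with polar-smooth vectors. In \eqref{eq:free}, both $\A\nabla\tau_0(v)+b$ and $\A\nabla|v|_*$ are parallel to $v$. Therefore, \emph{when $x$ and $y$ lie on the same patch, $k_*$ and $k_{-1}$ vanish at $r=0$}. Then $k_*/r$ and $k_{-1}/r$ are polar-smooth in the patch coordinates, and $|K^m|\lesssim\kappa+1/r$.

Let $w(x,y)=r^{-1}$ for points on the same patch and $w(x,y)=r^{-2}$ otherwise. For $0<\alpha<1$, the integral of $d^{-\alpha}$ over the part of $\Gamma$ within distance $r$ of $x$ is $\lesssim r^2(r+d(x))^{-\alpha}$. Summing over dyadic values of $r$, with $r\gtrsim d(x)$ on distinct patches, gives
\begin{equation}\label{eq:schur}
\int_\Gamma w(x,y)\,d(y)^{-\alpha}\,dy\lesssim d(x)^{-\alpha}.
\end{equation}
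By Schur's test with the weight $d^{-1/2}$, the kernels $w$ and $w\,(d(y)/d(x))^{\pm1/4}$ define bounded operators on $L^2(\Gamma)$. Together with \eqref{eq:split} and Lemma~\ref{lmm:had}, this shows that $K$ and $S:L^2(\Gamma)\to L^2(\Gamma')$ are polynomially bounded, as are their parts with superscripts $m$ and ``long''. All of them are holomorphic in $z$.

\begin{lmm}\label{lmm:bie}
Given an admissible $z$, the operator $I+K$ is invertible on $L^2(\Gamma)$, and
\[
\|(I+K)^{-1}\|\lesssim(\kappa/\im z)^2,\qquad u(z)=2S(I+K)^{-1}g .
\]
\end{lmm}
\begin{proof}
Consider the hard case. For $\varphi\in L^2(\Gamma)$, the function $u=S\varphi$ solves $a_z^{\R^3}(u,v)=\int_\Gamma\varphi\bar v$. So its conormal derivatives $g_\Omega$ and $g_{\mathcal O}$, taken outwards from $\Omega$ and from $\mathcal O$, add up to $\varphi$. The classical jump relations
\[
2g_\Omega=(I+K)\varphi,\qquad 2g_{\mathcal O}=(I-K)\varphi
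\]
hold for smooth $\varphi$ supported away from the edges, and hence by density for all $\varphi$. If $g_\Omega=0$, then \eqref{eq:coer} gives $u=0$ in $\Omega$, then in $\mathcal O$, and so $\varphi=0$.

Conversely, given $g_\Omega\in L^2(\Gamma)$, solve the hard problem in $\Omega$, then the Dirichlet problem in $\mathcal O$ with the same trace, and put $\varphi=g_\Omega+g_{\mathcal O}$. To estimate $\varphi$, dilate space by $\kappa$. The domains are then uniformly Lipschitz, the coefficients are uniformly smooth, and the coercivity constant is $\gtrsim\im z/\kappa$. Hence $\|u\|_{H^1(\R^3)}\lesssim(\kappa/\im z)^2\|g_\Omega\|$.

We now use Ne\v cas' theorem \cite[Theorem 4.24]{McL}. For $u\in H^1$ with $\mathcal Lu\in L^2$ on a Lipschitz domain, it bounds the $H^1$ norm of the trace by a constant times the sum of the $L^2$ norm of the conormal derivative, $\|u\|_{H^1}$ and $\|\mathcal Lu\|_{L^2}$. The same holds with the two boundary norms exchanged. Apply it to the pieces of $u$ in a partition of unity at unit scale, first in $\Omega$ and then in $\mathcal O$, and sum the squares. This gives $\|g_{\mathcal O}\|\lesssim\|g_\Omega\|+\|u\|_{H^1}$, and the claim follows. Exchanging $\Omega$ and $\mathcal O$ gives the same bound for $(I-K)^{-1}$.

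Transposition of $\mathcal L_z$ replaces $b$ by $-b$. So in the soft case $I+K$ is the transpose of the hard operator $I-K$ for the reversed flow, and it obeys the same bound. Extend $u(z)$ to $\mathcal O$ by the solution with matching conormal derivative. Green's formula gives $u=S\varphi$, where $\varphi$ is the jump of $u$, and the transposed jump relation gives $(I+K)\varphi=2g$.
\end{proof}

\section{Common structure: a hierarchy of damped problems}

\subsection{Two bases}
For $H\in\{h_0,h\}$, cut $(0,1)$ into intervals $I$ at the multiples of $H$ and at the points $2^{-j}H$ and $1-2^{-j}H$, $j\ge1$. The local cosine functions \cite{CM}
\[
(2/|I|)^{1/2}\,\varpi_I(\eta)\cos\big(\pi(n+\tfrac12)(\eta-\inf I)/|I|\big),\qquad n\ge0,
\]
form an orthonormal basis of $L^2(0,1)$. The smooth window $\varpi_I$ is supported in $I$ dilated by $3/2$, and $|\varpi_I^{(j)}|\lesssim|I|^{-j}$. Tensor products on each patch give a basis $\Bas(H)$ of $L^2(\Gamma)$. It is orthonormal for the Lebesgue measure in patch coordinates, which we use from now on. The same construction applies to any finite list of patches.

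A basis function is \emph{moderate} if, in both variables,
\[
n\le\kappa^{c\delta}(1+\kappa|I|)\qquad\text{and}\qquad|I|\ge\kappa^{-N'},
\]
where the constant $N'$ is chosen according to the accuracy required. For $s\gtrsim1/\kappa$, let $\mathbb X(s)$ be the span of the moderate functions whose support meets the strip $\{d\lesssim s\}$. In either basis $\dim\mathbb X(s)\lesssim\kappa^{2+c\delta}s$, and $\mathbb X(1)$ covers the whole surface.

\begin{dfn}
A \emph{program} reads finitely many basis coefficients, repeatedly forms linear combinations of two known numbers, and returns finitely many coefficients. All coefficients read and returned are those of moderate functions. The \emph{length} of a program is the total number of its inputs, instructions and outputs.

An operator has \emph{cost} $L$ if, for every $N$, one can generate in $O(L)$ operations a program within $\kappa^{-N}$ of it in operator norm. An operator $F(z)$ is \emph{fast} if, for every $N$, there is such a program of length $O(\kappa^{2+c\delta}/\im z)$ which can be generated in $O(\kappa^{2+c\delta}(1+1/\im z))$ operations.
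\end{dfn}
The same terms are used for matrices. Lengths add up under sums and products of polynomially bounded operators. Logarithmic factors, such as those due to sorting indices, are absorbed in $\kappa^{c\delta}$.

\subsection{Fast summation}
The next lemma is the butterfly algorithm \cite{MB,CDY}, arranged with a bounded number of levels so that $\mathcal C^\infty$ phases suffice. Its local expansions are exponentials with polynomial amplitudes, as for GPWs.

\begin{lmm}\label{lmm:but}
Given $d_0\in\{1,2\}$ and $1\le\lambda\le\kappa^C$, consider a real function $\phi$ on $[0,1]^{d_0}\times[0,1]^{d_0}$ which has bounded derivatives and can be evaluated in $O(\kappa^{c\delta})$ operations. For any $N_0\le\kappa^C$ points $x_i$ and $y_j$, the matrix $(e^{\mi\lambda\phi(x_i,y_j)})$ has cost $\kappa^{c\delta}(N_0+\lambda^{d_0})$.
\end{lmm}
\begin{proof}
Let $M=\lceil\kappa^\delta\rceil$ and let $J$ be the least integer with $M^J\ge\lambda$. At level $l\in\{0,\dots,J\}$ use target cubes of side $M^{-1-l}$ and source cubes of side $M^{l-J}$. Let $y$ belong to a source cube with center $y_0$. In coordinates scaled to a target cube, the derivatives of order $j\ge1$ of $\lambda(\phi(\cdot,y)-\phi(\cdot,y_0))$ are $O(M^{-j})$. So the field created by this source cube, divided by $e^{\mi\lambda\phi(\cdot,y_0)}$, differs from its polynomial interpolant of degree $n_0$ by $O(M^{-n_0})$ times the $\ell^1$ norm of the sources.

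At level $0$ compute these interpolants directly. Each interpolant of level $l+1$ is then computed from $M^{d_0}$ interpolants of level $l$. At level $J$ evaluate them at the $x_i$. Each level has $M^{d_0(J+1)}\le M^{2d_0}\lambda^{d_0}$ pairs of cubes. The number of levels is bounded, so a large fixed $n_0$ gives any accuracy $\kappa^{-N}$.
\end{proof}

A \emph{wave kernel} on a pair of patches is a function $e^{\mi\kappa_1\tau}a$, with $0\le\kappa_1\lesssim\kappa$, whose amplitude $a$ has the following properties. It is supported where $r\ge\ell$ and $\tau\le20t_0$. It satisfies $|\partial^\alpha a|\lesssim\kappa^C(\kappa^{c\delta}/r)^{|\alpha|}$. It can be evaluated to any accuracy $\kappa^{-N}$ in $O(\kappa^{c\delta})$ operations. Taking $\kappa_1=\re z$, the factor $e^{-\tau\im z}$ satisfies these derivative bounds uniformly in $\im z>0$.

\begin{lmm}\label{lmm:wave}
Given $1/\kappa\lesssim s\le1$, the following operations have cost $\kappa^{2+c\delta}s$:
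\begin{enumerate}
\item[(i)] the change from either basis to the other on $\mathbb X(s)$, and its adjoint;
\item[(ii)] the application, in either basis, of a wave kernel supported in $\{d(x),d(y),r\lesssim s\}$.
\end{enumerate}
\end{lmm}
\begin{proof}
(i) A basis function that meets the strip is supported in a strip of comparable width. By integration by parts, a moderate function of one basis is a combination of moderate functions of the other, with a larger $c$, up to a negligible error. Work in one variable at a time. Evaluate the expansion at Gauss nodes, $\kappa^{c\delta}$ of them per interval of $\Bas(h_0)$, and integrate against the new basis. On each window both steps are exponential sums, to which Lemma~\ref{lmm:but} applies with $d_0=1$, $\phi=xy$ and $\lambda\simeq\kappa^{c\delta}(1+\kappa|I|)$.

(ii) The kernel has derivatives $O(\kappa^{C+(1+c\delta)|\alpha|})$. So its entries in $\Bas(h_0)$ which involve a non-moderate function have Hilbert--Schmidt norm $O(\kappa^{-N})$. By Gauss quadrature, it remains to sum the kernel between two sets of $\kappa^{2+c\delta}s$ nodes.

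Split the amplitude smoothly into dyadic pieces $r\simeq r_0$, with $\ell\le r_0\lesssim s$. For each piece, cut the patches into squares of side about $r_0\kappa^{-(c+1)\delta}$. At most $\kappa^{c\delta}s/r_0^2$ pairs of squares meet the support, and each node occurs in $O(\kappa^{c\delta})$ of them. On each pair, replace $a$ by an interpolating polynomial of high fixed degree, which separates the variables. After rescaling, Lemma~\ref{lmm:but} applies with $d_0=2$ and $\lambda\le1+\kappa r_0$. Finally $(1+\kappa r_0)^2s/r_0^2\lesssim\kappa^{2+2\delta}s$.
\end{proof}

\subsection{Fast operators are stable under inversion}

\begin{prop}\label{prop:inv}
Given $\kappa_1\in\R$ and $\kappa^{-C}\lesssim\sigma<\sigma^\sharp\le\kappa$, let $\Delta$ be the closed disc with center $\kappa_1+\mi\sigma^\sharp$ and radius $\sigma^\sharp-\sigma/2$. Consider a family of operators $F$, holomorphic near $\Delta$, such that:
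\begin{itemize}
\item $F$ and $(I+F)^{-1}$ are polynomially bounded on $\Delta$;
\item $F(z)$ is fast, uniformly for $z\in\Delta$;
\item $F$ is negligible at the center of $\Delta$.
\end{itemize}
Then $Q=(I+F)^{-1}-I$ is fast at $\kappa_1+\mi\sigma$.
\end{prop}
\begin{proof}
Choose a bounded integer $J$ and a ratio $M\in(1,\kappa^\delta]$ with $M^J\sigma=\sigma^\sharp$. Put $\sigma_j=M^j\sigma$ and $z_j=\kappa_1+\mi\sigma_j$. Use programs for $F(z)$ of accuracy $\epsilon=\kappa^{-N_1}$ and of length at most $L/\im z$, where $L\lesssim\kappa^{2+c\delta}$. We construct programs $\widetilde Q_j$ for $Q(z_j)$, of length $L_j$ and error $\epsilon_j$, by descending induction. The program $\widetilde Q_J$ is empty.

{\bf Step 1: the recurrence.} Put $z(\zeta)=z_{j+1}+\zeta(z_j-z_{j+1})$ and expand
\[
F(z(\zeta))=\sum_{n\ge0}F_n\zeta^n,\qquad(I+F(z(\zeta)))^{-1}=\sum_{n\ge0}R_n\zeta^n .
\]
The disc with center $z_{j+1}$ and radius $\sigma_{j+1}-\sigma_j/2$ lies in $\Delta$. Cauchy's estimate on it gives
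\[
\|F_n\|+\|R_n\|\lesssim\kappa^Ce^{-n/(2M)}.
\]
Hence there is $P\lesssim M\log\kappa$ such that the norms of the terms with $n\ge P$ add up to at most $\epsilon$. For a vector $f$, the vectors $x_n=R_nf$ satisfy
\begin{equation}\label{eq:rec}
x_0=R_0f,\qquad x_n=-R_0\sum_{i=1}^nF_ix_{n-i},\qquad R_0=I+Q(z_{j+1}),
\end{equation}
and $Q(z_j)f=\sum_nx_n-f$. The program $\widetilde Q_j$ runs \eqref{eq:rec} for $n<P$ and returns this sum, with two replacements. First, $R_0$ is replaced by $I+\widetilde Q_{j+1}$. Second, each $F_i$ is replaced by the $P$-point trapezoidal rule for its Cauchy integral over $|\zeta|=1$, using the programs for $F$. The aliasing error of this rule is $\sum_{l\ge1}F_{i+lP}$, so each $F_i$ is obtained with error $O(\epsilon)$.

{\bf Step 2: the error.} The recurrence is forward substitution for a block lower triangular Toeplitz matrix of order $P$, with blocks $I+F_0,F_1,F_2,\dots$ Its inverse has blocks $R_n$, so it is polynomially bounded. The program solves exactly a system of the same form, whose diagonal block is $(I+\widetilde Q_{j+1})^{-1}$. The two matrices differ by $O(\kappa^C(\epsilon_{j+1}+\epsilon))$. Therefore $\epsilon_j\lesssim\kappa^C(\epsilon_{j+1}+\epsilon)$. Since $J$ is bounded, $\epsilon_0\le\kappa^{-N}$ if $N_1$ is large.

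{\bf Step 3: the length.} On $|\zeta|=1$ we have $\im z\ge\sigma_j$. So all the sums in \eqref{eq:rec} together take $O(P^3L/\sigma_j)$ instructions. The program $\widetilde Q_{j+1}$ is called $P$ times, and each of its outputs enters a bounded number of further additions outside these sums. Coordinates of $f$ that no subprogram reads do not contribute to $\sum_nx_n-f$. Thus $L_j\lesssim PL_{j+1}+P^3L/\sigma_j$, which gives
\[
\sigma_jL_j\lesssim(\log\kappa)\,\sigma_{j+1}L_{j+1}+P^3L .
\]
After at most $J$ steps we obtain $\sigma_jL_j\lesssim\kappa^{4\delta}L$. To generate $\widetilde Q_0$, one generates the programs for $F$ at $JP$ points and then writes $\sum_jL_j$ instructions. This is within the required bound.
\end{proof}

\section{Construction of the programs}
We want to bring the integral equation into the form required by Proposition~\ref{prop:inv}. The road map is as follows:
\begin{enumerate}
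\item show that the contribution of long travel times is fast;
\item split off an invertible near field, and invert it at the scale of the wavelength, edges and corners included;
\item show that the remaining short range interactions, near the edges and along the patches, are fast.
\end{enumerate}

\subsection{Long travel times}

\begin{prop}\label{prop:long}
Given an admissible $z$, the operators $K^{\lo}$ and $S^{\lo}$ are fast. They are negligible if $\im z\ge\kappa^\delta$.
\end{prop}
\begin{proof}
The last claim follows from \eqref{eq:split} and Lemma~\ref{lmm:had}(ii). So let the given frequency be $\kappa_1+\mi\sigma$ with $\sigma<\kappa^\delta$. From now on $z$ ranges over the disc $\Delta$ of Proposition~\ref{prop:inv} with $\sigma^\sharp=\kappa^\delta$. Thus $\kappa_1\simeq\kappa$ and $|z-\kappa_1|\le2\kappa^\delta$. Put $Y=T(I-T)^{-1}$. A subscript $0$ refers to the constant medium found outside $\ball_R$.

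{\bf Step 1: reduction to a bounded region.} Let $r_1>0$ be such that $\tau_0(v)\ge t_0$ implies $|v|\ge r_1$. Take a smooth function $\theta$ equal to $1$ on $\ball_{R+1}$ and supported in $\{|x|^2\le(R+1)^2+r_1^2/2\}$. By the finite speed of propagation,
\begin{equation}\label{eq:Gloc}
G^{\lo}=\pi\,(\theta Z\theta)(I+\theta Y\theta)(\theta T\theta)\,\iota\qquad\text{on }\ball_R\times\ball_R .
\end{equation}
Since $Y=T+T(I-T)^{-1}T$ and $T$ has a smooth kernel, $\theta Y\theta$ is polynomially bounded on $L^2(\R^3)^2$. Moreover
\begin{equation}\label{eq:left}
(I+\theta Y\theta)(I-\theta T\theta)=I+\theta YW,\qquad W=(1-\theta^2)T\theta=(1-\theta^2)T_0\theta .
\end{equation}
We claim that $\theta YW$ is negligible. The time window $\sum_{n\ge1}\psi^{*n}$ of $Y_0$ is smooth and vanishes for $t\le t_0$. By \eqref{eq:free}, the kernel of $\theta Y_0W$ is therefore
\[
\theta(x)\theta(y)\int e^{\mi z(\tau_0(x-x')+\tau_0(x'-y))}\,(1-\theta^2(x'))\,a(x,x',y;z)\,dx' .
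\]
Here $a$ is a polynomial in $z$ with smooth coefficients, supported where $|x-x'|\ge r_1$ and $r_1\le|x'-y|\le1$. At a critical point of the phase, $x'$ lies on the segment $[y,x]$, so that
\[
|x'|^2\le\max(|x|^2,|y|^2)-|x-x'|\,|x'-y|<(R+1)^2 .
\]
Such points lie outside the support of $1-\theta^2$. Integration by parts shows that $\theta Y_0W$ is negligible. Next, the finite speed of propagation gives $T-T_0=(T-T_0)\theta$ and $(T-T_0)W=0$. Since $Y-Y_0=(I-T)^{-1}(T-T_0)(I+Y_0)$, we get
\[
\theta YW=\theta Y_0W+\theta(I-T)^{-1}(T-T_0)\,\theta Y_0W ,
\]
which proves the claim.

{\bf Step 2: factorization through surfaces.} Take $x_0,y_0\in\supp\theta$ with $t_0\le\tau(x_0,y_0)\le4t_0$. Let $\Sigma$ be a small flat square, centered at the midpoint of the ray from $y_0$ to $x_0$ and orthogonal to it. Let $\beta$ be a cutoff on $\Sigma$ equal to $1$ near its center. By Lemma~\ref{lmm:had}(iii) and stationary phase \cite[Section 7.7]{Hor}, for $x$ and $y$ in small balls around $x_0$ and $y_0$,
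\begin{equation}\label{eq:huy}
e^{\mi\kappa_1\tau(x,y)}q(x,y)=\kappa_1\int_\Sigma\beta(p)^2e^{\mi\kappa_1\tau(x,p)}e^{\mi\kappa_1\tau(p,y)}\,dp ,
\end{equation}
where $q$ and $1/q$ have bounded derivatives and explicit expansions in powers of $1/\kappa_1$.

Cover the compact set of such pairs $(x_0,y_0)$ by finitely many of these products of balls, indexed by $i$. Take a subordinate partition of unity $\vartheta_i$, and cutoffs $f_i,f_i'$ in the two balls with $f_i(x)f_i'(y)=1$ on $\supp\vartheta_i$. Multiply the kernel of $\theta T\theta$ by $\kappa_1\vartheta_ie^{-\mi\kappa_1\tau}/q_i$. By Lemma~\ref{lmm:had}(ii), the result has derivatives $O(\kappa^{C+\delta|\alpha|})$. Expand it in a $2\pi$-periodic Fourier series in $(x,y)$, and keep the modes $(\mathbf j,\mathbf j')$ of size at most $\kappa^{2\delta}$. The coefficients form a matrix $\mathsf D(z)$, holomorphic in $z$ and computable in $O(\kappa^{c\delta})$ operations. Define $\mathsf D'(z)$ in the same way from $Z$. Then \eqref{eq:huy} gives
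\begin{equation}\label{eq:fact}
\theta T\theta\approx\mathcal S\,\mathsf D\,\mathcal A,\qquad\theta Z\theta\approx\mathcal S\,\mathsf D'\mathcal A,
\end{equation}
up to kernels that are negligible with all their derivatives. Here
\begin{align*}
(\mathcal Av)_{i,\mathbf j'}(p)&=\beta_i(p)\int e^{\mi\kappa_1\tau(p,y)}f_i'(y)e^{\mi\mathbf j'\cdot y}v(y)\,dy,\qquad p\in\Sigma_i,\\
(\mathcal S\varphi)(x)&=\sum_{i,\mathbf j}f_i(x)e^{\mi\mathbf j\cdot x}\int_{\Sigma_i}e^{\mi\kappa_1\tau(x,p)}\beta_i(p)\varphi_{i,\mathbf j}(p)\,dp .
\end{align*}
These two operators do not depend on $z$, and they involve $O(\kappa^{c\delta})$ functions on squares.

{\bf Step 3: the operator $\mathcal A\mathcal S$.} Each block of $\mathcal A\mathcal S$ has a kernel
\[
\int e^{\mi\kappa_1(\tau(p,x')+\tau(x',p'))}a(p,x',p')\,dx',\qquad|\partial^\alpha a|\lesssim\kappa^{2\delta|\alpha|},
\]
where $x'$ stays at a distance $\gtrsim1$ from $p$ and $p'$. Use a fine partition of unity in $(p,x',p')$, independent of $\kappa$. The pieces without critical points are negligible. On the others, take one Cartesian coordinate of $x'$ along the ray, and apply stationary phase in the two remaining coordinates. By Lemma~\ref{lmm:had}(iii), the critical point is non-degenerate and the critical value is $\tau(p,p')$, whatever the first coordinate. Each term of the expansion gains a factor $\kappa^{-1+4\delta}$. Integrating in the first coordinate gives a wave kernel supported in $\{r\gtrsim1\}$, up to $O(\kappa^{-N})$. By Lemma~\ref{lmm:wave}, $\mathcal A\mathcal S\,\mathsf D(z)$ has cost $\kappa^{2+c\delta}$. Since $\im z\le2\kappa^\delta$, it is fast.

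{\bf Step 4: inversion.} By \eqref{eq:left} and \eqref{eq:fact}, $I+\theta Y\theta$ is a left inverse of $I-\mathcal S\mathsf D\mathcal A$ up to a negligible error. As $\mathcal S\mathsf D\mathcal A$ is compact, $I-\mathcal S\mathsf D\mathcal A$ is invertible, and its inverse differs negligibly from $I+\theta Y\theta$. Hence
\[
Q:=(I-\mathcal A\mathcal S\mathsf D)^{-1}-I=\mathcal A(I-\mathcal S\mathsf D\mathcal A)^{-1}\mathcal S\mathsf D
\]
is polynomially bounded on $\Delta$. The matrix $\mathsf D$ is negligible at the center of $\Delta$. So Proposition~\ref{prop:inv} shows that $Q$ is fast at $\kappa_1+\mi\sigma$.

By \eqref{eq:Gloc} and \eqref{eq:fact}, $G^{\lo}\approx\pi\mathcal S\mathsf D'Q\mathcal A\iota$ on $\ball_R\times\ball_R$, derivatives included. When the kernels of $\mathcal S$ and $\mathcal A$, or their first derivatives, are restricted to $\Gamma$ or $\Gamma'$, they are wave kernels. Lemma~\ref{lmm:wave} concludes the proof.
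\end{proof}

\subsection{The near field}
Fix a truncation order $m\ge2$, and a smooth function $\omega$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Write $\omega_s=\omega(r/s)$, and let $\mathbf 1_=$ be the indicator of pairs of points on the same patch. Products with these functions are products of kernels. We compare $z$ with the strongly damped frequency
\[
\boxed{\ z^\sharp=\kappa+\mi\kappa\ }
\]
by setting $D=K^m(z)-K^m(z^\sharp)$ and
\begin{gather*}
B_0=I+K^m(z^\sharp)+\omega_\ell D,\qquad B_1=\mathbf 1_=(\omega_h-\omega_\ell)D,\qquad B=B_0+B_1,\\
E=\mathbf 1_=(1-\omega_h)D+(1-\mathbf 1_=)(1-\omega_\ell)D .
\end{gather*}
Then $I+K^m=B+E$, and both $B_1$ and $E$ are sums of wave kernels.

By Lemmas~\ref{lmm:had} and \ref{lmm:bie} and Proposition~\ref{prop:long}, the inverse of $I+K^m(z^\sharp)$ has norm $O(1)$. Formula \eqref{eq:K} gives $|D|\lesssim\kappa/r$ in general, and $|D|\lesssim\kappa+1/r$ on a single patch. So Schur's test yields
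\begin{equation}\label{eq:small}
\|\omega_\ell D\|\lesssim\kappa\ell=\kappa^{-\delta},\qquad\|B_1\|\lesssim\kappa h^2+h\lesssim\kappa^{-2\delta}.
\end{equation}
It follows that $B_0^{-1}$ and $B^{-1}$ are holomorphic and have norm $O(1)$ for admissible $z$.

The next lemma deals with the singularities at edges and corners. It does not need their explicit form.

\begin{lmm}\label{lmm:loc}
Given an admissible $z$, consider a moderate function $e\in\Bas(h_0)$, and let $\Lambda$ be $B_0^{-1}$ or $\omega_\ell G^m$. In $O(\kappa^{c\delta})$ operations one can compute $\Lambda e$ to accuracy $\kappa^{-N}$, as a combination of moderate functions of $\Bas(h_0)$ located within $O(\kappa^{\delta-1})$ of $\supp e$.
\end{lmm}
\begin{proof}
{\bf Step 1: vector fields.} Let $\varrho(t)=\kappa^{-1}\tanh(\kappa t(1-t))$. Then $\varrho\simeq|I|$ on the support of each window $\varpi_I$ of $\Bas(h_0)$, and $|\varrho^{(j)}|\lesssim\kappa^{j-1}$. Take a smooth function $\chi_*$ equal to $1$ near $0$, with $\chi_*(t)+\chi_*(1-t)=1$.

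Given an edge, choose coordinates $(\eta_1,\eta_2)$ on the two adjacent patches in which the edge is $\{\eta_2=0\}$, with its common parametrization. Define the vector field $\varrho(\eta_1)\chi_*(\eta_2)\partial_{\eta_1}$ on these two patches, and extend it by zero. We write $V$ for any of these fields, and $V^j$ for any product of $j$ of them. On each patch, $\varrho(\eta_1)\partial_{\eta_1}$ and $\varrho(\eta_2)\partial_{\eta_2}$ are signed sums of two such fields.

The fields are tangent to the edges and agree across them. So, for the position vector $x$, the function $V^jx$ is continuous on $\Gamma$ and has a bounded gradient on each patch. Hence $|V^jx-V^jy|\lesssim r$. The same holds for the patch coordinates when $x$ and $y$ lie on one patch.

Let $k$ be the kernel of $B_0-I$ or of $\omega_\ell G^m$. Up to patchwise smooth factors it is a function of $y$ and $x-y$, taken in space for distinct patches and in coordinates for a single patch. By \eqref{eq:K}, a derivative in the first argument costs a factor $O(1+\kappa r)$, and a derivative in the second costs $O(\kappa+1/r)$. The kernel also decays exponentially in $\kappa r$. Letting each field act on both variables at once, we get
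\begin{equation}\label{eq:class}
|V^jk|\lesssim(1+\kappa r)^{-i}\,w\qquad\text{for all }i,j\ge0 .
\end{equation}

{\bf Step 2: three estimates.} Let $x_e\in\supp e$, and allow also $\Lambda=B_0$. We claim that, for all $j$ and for some $\alpha>0$ independent of $\kappa$,
\begin{equation}\label{eq:three}
\|V^j\Lambda e\|\lesssim\kappa^{c\delta j},\qquad
\big\|(\kappa|x-x_e|)^j\Lambda e\big\|\lesssim1,\qquad
\|d^{-\alpha}\Lambda e\|\lesssim\|d^{-\alpha}e\| .
\end{equation}
We use the commutator method, as in \cite{Beals}. The flow of $V$ is bi-Lipschitz and preserves each patch. By \eqref{eq:schur} and \eqref{eq:class}, the conjugate by this flow of the operator with kernel $k$ is differentiable in norm. Its derivative is the commutator with $V$, whose kernel $Vk+k\operatorname{div}V(y)$ satisfies \eqref{eq:class} again. Differentiability passes to inverses, with $[V,B_0^{-1}]=-B_0^{-1}[V,B_0]B_0^{-1}$. Thus all iterated commutators of $\Lambda$ with the fields have norm $O(1)$. Since $\|V^je\|\lesssim\kappa^{c\delta j}$, this proves the first estimate.

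A commutator with a component of $\kappa(x-x_e)$ multiplies $k$ by $O(\kappa r)$. The same argument therefore proves the second estimate.

For the third, put $t=d(y)/d(x)$. For $\alpha\le1/8$, conjugation by $d^{-\alpha}$ changes $k$ by $(t^\alpha-1)k=O(\alpha(t^{1/4}+t^{-1/4})w)$. By \eqref{eq:schur}, this is an operator of norm $O(\alpha)$. So $d^{-\alpha}B_0d^\alpha$ has a bounded inverse for small $\alpha$, and the third estimate follows.

Now expand $\Lambda e$ in $\Bas(h_0)$. By the first estimate and integration by parts, we may discard the indices $n>\kappa^{(c+1)\delta}$. By the second, we may discard the windows farther than $\kappa^{\delta-1}$ from $x_e$. By the third, we may discard those with $|I|<\kappa^{-N'}$, for a large constant $N'$. The error is $O(\kappa^{-N})$, and $O(\kappa^{c\delta})$ functions remain. The constant $N'$ only contributes a factor $(N'\log\kappa)^2$ to this number.

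{\bf Step 3: computation.} Let $e',e''$ be moderate, and let $k$ also denote the operator with kernel $k$. By \eqref{eq:three} and the Sobolev embedding, the quadrature rule of Section~\ref{ssec:prelim} applies to $\int(ke')e''$ in coordinates scaled to $\supp e''$. It requires $O(\kappa^{c\delta})$ values $(ke')(x)$, at points where $d(x)$ is at least a negative power of $\kappa$.

To compute such a value, let $\eta^*$ be the coordinates of a point nearest to $x$ on the patch of $e'$. Then $|\eta-\eta^*|\lesssim r$. Subdivide both sides of the rectangle $\supp e'$ dyadically towards $\eta^*$, down to a large negative power of $\kappa$. The two omitted strips contribute $O(\kappa^{-N})$, because $w\lesssim1/(r\,d(x))$. The quadrature rule applies on each of the $O(\log^2\kappa)$ remaining rectangles. So each matrix entry of $k$ takes $O(\kappa^{c\delta})$ operations. This settles the case $\Lambda=\omega_\ell G^m$.

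To obtain $B_0^{-1}e$, minimize $\|B_0\varphi-e\|$ over the span of the functions retained in Step 2. The minimizer is quasi-optimal, because $B_0$ and its inverse have norm $O(1)$. By Step 2 for $\Lambda=B_0$, this least squares problem can be truncated to $O(\kappa^{c\delta})$ rows. Its singular values are $\simeq1$, so the errors in its entries are not amplified by more than a power of its size. We solve it directly.
\end{proof}

From now on put $s=\min(1,\kappa^\delta/\im z)$. The kernel $D$ decays exponentially in $r\im z$. So multiplying $B_1$ or $E$ by $\omega_s$ changes them negligibly.

\begin{cor}\label{cor:B}
Given an admissible $z$ and $s\le s'\le1$, the restriction of $B^{-1}$ to $\mathbb X(s')$ has cost $\kappa^{2+c\delta}s'$, in either basis.
\end{cor}
\begin{proof}
By \eqref{eq:small}, a bounded number of terms of $B^{-1}=\sum_j(-B_0^{-1}B_1)^jB_0^{-1}$ gives the accuracy $\kappa^{-N}$. Apply $B_0^{-1}$ column by column, using Lemma~\ref{lmm:loc}, and apply $\omega_sB_1$ using Lemma~\ref{lmm:wave}. Each factor widens the strip by $O(s)$. The range of indices returned by the program for $\omega_sB_1$ is determined by that kernel alone, so $c$ does not grow with the number of terms.
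\end{proof}

\subsection{Grazing interactions}
Short range interactions take place all over each patch, so Lemma~\ref{lmm:wave} would only give them the cost $\kappa^{2+c\delta}$. The missing factor $s$ is gained in the basis $\Bas(h)$. Away from the edges, its elements are sums of four plane waves times a window of width $h$, with frequencies in a shifted lattice of spacing $\pi/h$.

\begin{lmm}\label{lmm:graze}
Consider on one patch a kernel $e^{\mi\kappa_1\tau}a$, which is a wave kernel with $|\partial^\alpha a|\lesssim\kappa^Ch^{-|\alpha|}$. Assume that it is supported where $h\le r\le2s$ and $d(x),d(y)\gtrsim\kappa^\delta h$. Then it has cost $\kappa^{2+c\delta}s$ in the basis $\Bas(h)$.
\end{lmm}
\begin{proof}
Let $\eta$ and $\eta+v$ be the coordinates of $y$ and $x$, and write $\tau=f(\eta,v)$. Use a smooth partition of unity into the following tiles:
\begin{itemize}
\item $\eta$ lies in a square of side $\simeq h$;
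\item $|v|$ lies in an interval around some $r_0\gtrsim h$, whose length is a small fixed multiple of $h$;
\item the direction of $v$ lies in an arc of length $\simeq h\,r_0^{-1/2}$.
\end{itemize}
Let $v_\parallel$ and $v_\perp$ be the components of $v$ along and across the central direction of the arc. On the tile $v_\parallel\simeq r_0$ and $|v_\perp|\lesssim h_\perp:=h\,r_0^{1/2}$. In the scaled variables $(\eta/h,v_\parallel/h,v_\perp/h_\perp)$, the tile has bounded size. The cutoff of the tile and the windows have bounded derivatives in these variables, and those of $a$ are $O(\kappa^C)$.

Since $\tau/r$ is polar-smooth, $f=v_\parallel f_1(\eta,v_\parallel,v_\perp/v_\parallel)$, where $f_1$ has bounded derivatives. Taylor's formula in the last argument gives
\[
f=\Big[v_\parallel f_1(\eta,v_\parallel,0)+v_\perp\partial_3f_1(\eta,v_\parallel,0)\Big]+\frac{v_\perp^2}{v_\parallel}\,f_2(\eta,v_\parallel,v_\perp/v_\parallel),
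\]
where $f_2$ has bounded derivatives. The scaled derivatives of order at least $2$ of the bracket are $O(h^2)$. All scaled derivatives of the last term are $O(h_\perp^2/r_0)=O(h^2)$. As $\kappa h^2\lesssim1$, the phase $\kappa_1f$ is affine on the tile, up to a function with bounded scaled derivatives.

Only $O(1)$ pairs of windows meet the tile. For a source frequency $\xi$ and a target frequency $\xi'$, the phase of the matrix entry is $\kappa_1f+\xi\cdot\eta-\xi'\cdot(\eta+v)$. By integration by parts, the contributions of the tile have a negligible sum outside the set
\[
|\xi'_\parallel-\kappa_1\partial_{v_\parallel}f|\le\frac{\kappa^\delta}h,\qquad
|\xi'_\perp-\kappa_1\partial_{v_\perp}f|\le\frac{\kappa^\delta}{h_\perp},\qquad
|\xi-\xi'+\kappa_1\partial_\eta f|\le\frac{\kappa^\delta}h ,
\]
where the derivatives of $f$ are taken at the center of the tile. This set contains $O(\kappa^{4\delta}r_0^{-1/2})$ pairs of frequencies, all of size $O(\kappa)$. For each of them, the quadrature rule of Section~\ref{ssec:prelim} computes the contribution in $O(\kappa^{c\delta})$ operations.

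There are $O(h^{-2})$ squares, $O(s/h)$ radial intervals, and $O(r_0^{1/2}/h)$ arcs for each interval. The powers of $r_0$ cancel, and the total number of contributions is $O(\kappa^{4\delta}h^{-4}s)=O(\kappa^{2+8\delta}s)$.
\end{proof}

\begin{prop}\label{prop:F}
Given an admissible $z$, the operator $F=B^{-1}(E+K^{\lo})$ is fast in the basis $\Bas(h)$.
\end{prop}
\begin{proof}
The term $B^{-1}K^{\lo}$ is negligible if $\im z\ge\kappa^\delta$. Otherwise it is fast, by Proposition~\ref{prop:long}, Lemma~\ref{lmm:wave}(i) and Corollary~\ref{cor:B} with $s'=1$.

For the other term, replace $E$ by $\omega_sE$ and put $s'=\min(1,\kappa^\delta s)$. Take a cutoff $\zeta$ on $\Gamma$, smooth at the scale $s'$, which vanishes where $d\le s'$ and equals $1$ where $d\ge2s'$. Split $\omega_sE=E'+E''$ by multiplying the kernel by $1-\zeta(y)$ and $\zeta(y)$. The kernel $E'$ is supported in a strip of width $O(s')$. So $B^{-1}E'$ has cost $\kappa^{2+c\delta}s$, by Lemma~\ref{lmm:wave} and Corollary~\ref{cor:B}.

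The kernel $E''$ only connects points of the same patch, and it vanishes unless $h\le2s$. Hence it is supported where $d\gtrsim\kappa^\delta h$. By Lemma~\ref{lmm:graze} it has a program of length $O(\kappa^{2+c\delta}s)$. It remains to apply $B^{-1}$ to the outputs of this program, with $O(\kappa^{c\delta})$ instructions for each.

On functions supported where $d\gtrsim\kappa^\delta h$, the operator $B$ differs negligibly from $I+K_0$, where $K_0=\mathbf 1_=\omega_hK^m(z)$. As in \eqref{eq:small}, $\|K_0\|\lesssim\kappa^{-2\delta}$. Moreover $K_0$ enlarges supports by $O(h)$. So on such functions $B^{-1}$ is given, to accuracy $\kappa^{-N}$, by a bounded number of terms of $\sum_j(-K_0)^j$.

In the variables $(\eta,v)$ we have
\[
|\partial_\eta^\alpha K_0|\lesssim(1+\kappa h)^{|\alpha|}(\kappa+1/|v|)\lesssim h^{-|\alpha|}(\kappa+1/|v|).
\]
Integration by parts in $\eta$ shows that, up to a negligible error, $K_0$ only connects basis functions whose window positions differ by $O(h)$ and whose indices $n$ differ by at most $\kappa^\delta$. These shifts add up under composition. Thus each relevant column of $B^{-1}$ is concentrated on a known set of $O(\kappa^{2\delta})$ entries.

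These entries are found by probing \cite{CPR}. On each patch, group the interior basis functions of frequency $O(\kappa)$ according to the residues modulo $\lceil\kappa^{2\delta}\rceil$ of their two window numbers and their two indices $n$. Columns in one group are concentrated on disjoint sets. So applying $B^{-1}$ to the sum of the functions in a group, by Corollary~\ref{cor:B} with $s'=1$, reveals all their columns. There are $O(\kappa^{8\delta})$ groups. This takes $O(\kappa^{2+c\delta})$ operations, which count towards the generation of the program and not towards its length.
\end{proof}

\section{Complexity of the scattering problem}

\begin{theorem}\label{thm:damped}
Given $\varepsilon>0$, $N>0$ and $C_0>0$, consider a medium and an obstacle satisfying Hypotheses~\ref{hyp:med} and \ref{hyp:obs}, in the hard or in the soft case. Then there are an algorithm and constants $C_*$, $\kappa_0$ with the following property. For $\kappa\ge\kappa_0$, $\kappa^{-C_0}\le\sigma\le1$ and $g$ satisfying \eqref{eq:data}, the algorithm performs at most
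\[
C_*\,\kappa^{2+\varepsilon}/\sigma
\]
operations and returns a combination $u_a$ of at most $C_*\kappa^{2+\varepsilon}$ functions of the basis $\Bas(h_0)$ on $\Gamma'$, such that
\[
\|u(\kappa+\mi\sigma)-u_a\|_{L^2(\Gamma')}\le\kappa^{-N}.
\]
The constants depend on $\varepsilon$, $N$, $C_0$, the medium, $\Gamma$, $\Gamma'$ and finitely many of the $C_\alpha$.
\end{theorem}
\begin{proof}
Let $\Delta$ be the closed disc with center $z^\sharp$ and radius $\kappa-\sigma/2$. All its points are admissible. On $\Delta$,
\[
B(I+F)=I+K^m+K^{\lo}=I+K+O(\kappa^{1-m}).
\]
By Lemma~\ref{lmm:bie}, if $m$ is large then $I+F$ has a polynomially bounded inverse on $\Delta$, and
\begin{equation}\label{eq:final}
u(z)=2(S^m+S^{\lo})(I+F)^{-1}B^{-1}g+O(\kappa^{C-m})\quad\text{in }L^2(\Gamma'),
\end{equation}
with $C$ independent of $m$. Fix $m$ so that this error is $O(\kappa^{-N-1})$.

The family $F$ is holomorphic and polynomially bounded, and it is fast by Proposition~\ref{prop:F}. It is negligible at $z^\sharp$, where $D=0$. Hence Proposition~\ref{prop:inv} shows that $Q=(I+F)^{-1}-I$ is fast at $z=\kappa+\mi\sigma$.

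We evaluate \eqref{eq:final} from right to left.
\begin{enumerate}
\item By \eqref{eq:data}, $g$ is approximated to any accuracy by its moderate coefficients in $\Bas(h_0)$. Compute them by quadrature.
\item Apply $B^{-1}$ by Corollary~\ref{cor:B}, change to $\Bas(h)$, apply $I+Q$, and change back.
\item Apply $S^{\lo}$ by Proposition~\ref{prop:long} and $(1-\omega_\ell)S^m$ by Lemma~\ref{lmm:wave}. The part $\omega_\ell S^m$ only occurs in the hard case with $\Gamma'=\Gamma$, where Lemma~\ref{lmm:loc} applies.
\end{enumerate}
Each step takes $O(\kappa^{2+c\delta}/\sigma)$ operations, generation included. All factors are polynomially bounded, so a large enough accuracy exponent at each step gives the total error $\kappa^{-N}$. The output is a combination of moderate functions. Since $c$ is absolute, it suffices to take $\delta\le\varepsilon/c$.
\end{proof}

For $\im z>0$, let $\mathcal R(z)$ be the inverse of $\mathcal L_z$ in $\Omega$ with the homogeneous hard or soft boundary condition. Let $\mathbf 1_R$ be the indicator function of $\Omega\cap\ball_{R+4}$.

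\begin{theorem}\label{thm:real}
In the setting of Theorem~\ref{thm:damped}, there are an algorithm and constants $C_*$, $\kappa_0$ with the following property. Let $\kappa\ge\kappa_0$, and let a number $\Theta\in[1,\kappa^{C_0}]$ be given such that
\begin{equation}\label{eq:res}
\limsup_{\sigma\downarrow0}\ \kappa\,\|\mathbf 1_R\mathcal R(\kappa+\mi\sigma)\mathbf 1_R\|_{L^2\to L^2}\le\Theta .
\end{equation}
Then, for $g$ satisfying \eqref{eq:data}, the outgoing solution $u=\lim_{\sigma\downarrow0}u(\kappa+\mi\sigma)$ exists in $H^1(\Omega\cap\ball_R)$. The algorithm returns $u_a$ with $\|u-u_a\|_{L^2(\Gamma')}\le\kappa^{-N}$ in at most
\[
C_*\,\Theta\,\kappa^{2+\varepsilon}
\]
operations.
\end{theorem}
\begin{proof}
By Appendix~\ref{app}, $u(z)$ extends holomorphically to a disc with center $\kappa$ and radius $\simeq1/\Theta$. It is polynomially bounded there in $H^1(\Omega\cap\ball_R)$, and hence in $L^2(\Gamma')$. Put $\sigma=\kappa^{-\delta}/\Theta$. Cauchy's estimate for the finite difference of order $J$ gives
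\[
u(\kappa)=\sum_{j=1}^J(-1)^{j+1}\binom Jj\,u(\kappa+\mi j\sigma)+O(\kappa^{C-\delta J}).
\]
Fix $J$ large, and apply Theorem~\ref{thm:damped}, with $\varepsilon/2$, $N+1$ and $C_0+1$, to each of the $J$ terms. The result follows for $\delta\le\varepsilon/2$.
\end{proof}

The bound \eqref{eq:res} is only needed at the wavenumber of interest. Moreover, the integral equation is never used on the real axis, so the interior resonances of the obstacle play no role.

\begin{cor}\label{cor}
In the setting of Theorem~\ref{thm:real}, let $b=0$, and let $\A=I$ and $\mu=1$ outside $\ball_R$. The number of operations is $O(\kappa^{2+\varepsilon})$ in each of the following cases:
\begin{itemize}
\item the obstacle is sound-soft and star-shaped with respect to the origin, possibly with edges and corners, while $\A-(x\cdot\nabla)\A$ and $\mu+x\cdot\nabla\mu$ are uniformly positive in $\Omega$;
\item the obstacle is smooth, sound-hard or sound-soft, and no generalized ray is trapped.
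\end{itemize}
\end{cor}
\begin{proof}
In these cases \eqref{eq:res} holds with $\Theta=O(1)$. See \cite{CWM,GPS} for the first case and \cite{MS,Vai} for the second.
\end{proof}

\section{Conclusion}
The results can be summed up in three points.
\begin{itemize}
\item The reduction from three dimensions to two, established locally for quasi-Trefftz spaces in \cite{IGS}, has a counterpart for the total work at high frequency. Scattering problems for the convected Helmholtz equation can be solved in $O(\Theta\kappa^{2+\varepsilon})$ operations, without meshing the volume.
\item The ray dynamics enters only through the factor $\Theta$. Caustics, tangencies of any order, and diffraction by edges and corners need no asymptotic description.
\item The common mechanism is Proposition~\ref{prop:inv}. Operators whose cost is inversely proportional to the damping keep this property under inversion.
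\end{itemize}

These are asymptotic statements in exact arithmetic. The constants have not been estimated, and we report no implementation. The following questions remain open:
\begin{itemize}
\item whether the same cost can be reached by a Galerkin method using the bases of \cite{IGS};
\item whether the smoothness of the coefficients can be relaxed, so as to include interfaces and mean flows that are singular at the edges;
\item whether the factor $\Theta$ can be reduced under strong trapping.
\end{itemize}

\appendix
\section{Continuation across the real axis}\label{app}
We show that \eqref{eq:res} implies the holomorphic extension used in Theorem~\ref{thm:real}. The argument is a variant of the resolvent gluing in \cite{Vod}.

Equip $H^1(\Omega)$, or $H_0^1(\Omega)$ in the soft case, with the norm $\|v\|_\kappa^2=\|\nabla v\|^2+\kappa^2\|v\|^2$. Let $\|\cdot\|'$ be the dual norm, and let $\mathcal F$ be the space of functionals supported in $\overline{\ball}_{R+2}$. We write $a_z$ for $a_z^\Omega$. Fix $z_1=\kappa+\mi\sigma_1$, where $\sigma_1>0$ is much smaller than $1/\Theta$ and the quantity in \eqref{eq:res} is at most $2\Theta$ at $\sigma=\sigma_1$. For $f\in\mathcal F$ put $v=\mathcal R(z_1)f$.

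We first prove that
\begin{equation}\label{eq:energy}
\|v\|_{\kappa,\,\Omega\cap\ball_{R+3}}\lesssim\kappa\Theta\|f\|' .
\end{equation}
Let $v_1$ solve $a_{z_1}(v_1,\cdot)+C_1\kappa^2(v_1,\cdot)=f$, with $C_1$ so large that $\|v_1\|_\kappa\lesssim\|f\|'$. Let $\chi_2\in\mathcal C^\infty_c(\ball_{R+3})$ equal $1$ near $\overline\ball_{R+2}$. Then $v-\chi_2v_1$ is the image under $\mathcal R(z_1)$ of $C_1\kappa^2\chi_2v_1-[\mathcal L_{z_1},\chi_2]v_1$, whose $L^2$ norm is $\lesssim\kappa\|f\|'$. So $\|\mathbf 1_Rv\|_{L^2}\lesssim\Theta\|f\|'$, and Caccioppoli's inequality gives \eqref{eq:energy}.

Take $\chi_0,\chi_1\in\mathcal C_c^\infty(\ball_{R+2})$ with $\chi_0=1$ near $\overline\ball_R$ and $\chi_1=1$ near $\supp\chi_0$. Put
\[
f_0=(1-\chi_1)f-[\mathcal L_{z_1},\chi_1]v,\qquad\mathcal P(z)f=\chi_1v+(1-\chi_0)G_0(z)f_0 ,
\]
where $G_0$ is given by \eqref{eq:free} for the medium at infinity. By \eqref{eq:energy}, $\|f_0\|'\lesssim\Theta\|f\|'$. Also $G_0(z_1)f_0=(1-\chi_1)v$, so that $\mathcal P(z_1)f=v$.

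A linear change of variables and conjugation by $e^{\mi z\,b\cdot\A^{-1}x}$ reduce $G_0$ to the free Helmholtz resolvent. Between cutoffs, the latter is entire, and its norm from $L^2$ to $H^j$ is $O(\kappa^{j-1})$ for $j=0,1,2$ and $|z-\kappa|\le2$ \cite[Theorem 3.1]{DZ}. Hence, between cutoffs, $G_0(z)$ has norm $O(\kappa)$ from $\|\cdot\|'$ to $\|\cdot\|_\kappa$.

Now define
\[
\mathcal M(z)f:=a_z(\mathcal P(z)f,\cdot)=a_z(\chi_1v,\cdot)+(1-\chi_0)f_0-[\mathcal L_z,\chi_0]G_0(z)f_0 .
\]
This is an entire family of operators on $\mathcal F$, and $\mathcal M(z_1)=I$. We have $a_{z_1}(\chi_1v,\cdot)=f-f_0$. For $|z-z_1|\le1$, both $a_z-a_{z_1}$ and $[\mathcal L_z,\chi_0]$ have norm $O(1/\kappa)$ from $\|\cdot\|_\kappa$ to $\|\cdot\|'$. Therefore $\|\mathcal M(z)\|\lesssim\Theta$ on this disc, and the Schwarz lemma gives
\[
\|\mathcal M(z)-I\|\lesssim\Theta|z-z_1| .
\]
So $\mathcal P(z)\mathcal M(z)^{-1}$ is holomorphic on a disc with center $\kappa$ and radius $\simeq1/\Theta$. It has norm $O(\kappa\Theta)$ from $\mathcal F$ to $H^1(\Omega\cap\ball_R)$, and it equals $\mathcal R(z)$ where $\im z>0$.

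In the hard case, apply this to the functional $\int_\Gamma g\,\bar\cdot\,$. In the soft case, take an extension $\widetilde g$ of $g$, supported in $\ball_R$ and polynomially bounded in $H^1$, and use $u(z)=\widetilde g-\mathcal R(z)\,a_z(\widetilde g,\cdot)$.

\end{document}
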